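\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\rra}{\rightrightarrows}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\WF}{WF}

\begin{document}

\title{Quantization of stacky symplectic groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that the multiplication of the stacky symplectic groupoid of any Poisson manifold lifts to an associative Fourier integral operator, and that such lifts are equivalent to star products on the base. This carries out the quantization program of Karasev, Weinstein and Zakrzewski modulo $O(\hbar^\infty)$, with no assumption of integrability, integrality or polarizability. In particular, Kontsevich's star product is the asymptotic expansion of a product which is associative, to all orders, on functions of frequency comparable to $1/\hbar$.
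\end{abstract}

\section{Introduction}

Symplectic groupoids were introduced by Karasev \cite{Kar}, Weinstein \cite{Wei} and Zakrzewski \cite{Zak} in order to quantize Poisson manifolds. Their program rests on the dictionary of semiclassical analysis, in which a symplectic manifold stands for a space of wave functions and a Lagrangian relation for a linear operator. The graph of the multiplication of a symplectic groupoid $\Sigma\rra M$ is a Lagrangian relation. It should therefore stand for an associative product, and the resulting algebra should quantize $M$. The model is the dual of a Lie algebra, for which $\Sigma=T^*G$ and the product is convolution on $G$.

In general there are three difficulties. The groupoid may not exist. If it exists, it may lack the prequantization and the polarization that would define its wave functions. Finally, the dictionary prescribes an operator only to leading order in $\hbar$, so it gives no reason for the product to be associative.

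Tseng and Zhu \cite{TZ1,TZ2} removed the first difficulty by allowing $\Sigma$ to be an \'etale stack. This is one of the origins of the theory of stacky Lie groups, and it motivated the description of the isotropy groups of $\Sigma$ as crossed modules by Trentinaglia and Zhu \cite{TrZ}. The question behind these constructions is whether the stacky groupoid can actually be quantized. To our knowledge it has remained open. We answer it to all orders in $\hbar$, and we find that passing to the stack also removes the other two difficulties.

A \emph{wave structure} on $\Sigma$ is a rule for gluing the wave functions of its Darboux charts by Fourier integral operators. A \emph{quantization} of $\Sigma$ is a wave structure together with elliptic Fourier integral operators $K$ and $\one$, associated with the multiplication and with the unit, such that
\[
K(K\otimes\id)=K(\id\otimes K),\qquad K(\one\otimes\id)=\id=K(\id\otimes\one)
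\]
modulo $O(\hbar^\infty)$. The wave functions concentrated along the units then form a deformation quantization of $M$. Our main result is the following.

\medskip

{\bfseries Theorem \ref{thm:main}.} {\em Let $\Sigma\rra M$ be the stacky symplectic groupoid of an arbitrary Poisson manifold. Restriction to the units is an equivalence from the groupoid of quantizations of $\Sigma$ to the groupoid of deformation quantizations of $M$. In particular, $\Sigma$ always has a quantization.}

\medskip

\noindent (The precise definitions are in Subsection \ref{ssec:quant}. The last assertion uses Kontsevich's theorem \cite{Kon}, which we do not reprove.)

The theorem has a consequence that does not mention stacks. Suppose for simplicity that $M$ is compact, and fix a Laplacian on it. Then every star product is equivalent to the asymptotic expansion of a family of bilinear Fourier integral operators $\star_\hbar$ for which
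\begin{equation}\label{eq:uniform}
\|(u\star_\hbar v)\star_\hbar w-u\star_\hbar(v\star_\hbar w)\|_{L^2}=O(\hbar^\infty)\,\|u\|_{L^2}\|v\|_{L^2}\|w\|_{L^2},
\end{equation}
uniformly for $u,v,w$ in the span of the eigenfunctions with eigenvalue at most $\delta\hbar^{-2}$, for some fixed $\delta>0$ (Theorem \ref{thm:local}). A formal star product says nothing about functions of such high frequency, since all its terms are then potentially of the same size.

Our definition of quantization is modelled on the work of Karasev and Maslov \cite{KM}. They glued sheaves of wave packets on symplectic manifolds, found the quantization rule for doing so, and constructed a product in the semiclassical approximation. Weinstein and Xu \cite{WX} prequantized symplectic groupoids, and Hawkins \cite{Haw} obtained $C^*$-algebras in examples where a suitable polarization is available. In the opposite direction, Cattaneo, Dherin and Felder \cite{CDF} and Karabegov \cite{Kab} extracted a formal symplectic groupoid from a star product.

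The closest earlier results concern the germ of the groupoid along its units. Cattaneo, Dherin and Weinstein \cite{CDW} developed an operator calculus for such germs. Cabrera \cite{Cab} proved that the tree part of Kontsevich's formula is the Taylor series of a smooth generating function for the multiplication. Cabrera and Ledesma \cite{CL} constructed associative half-densities on symplectic groupoids, which are the principal symbols of operators such as $K$. Theorem \ref{thm:main} supplies all the lower order terms at once, on the whole groupoid, and for nonintegrable Poisson manifolds as well.

We do not solve the associativity equation directly. We first quantize the target map near each point, by an obstruction argument like the one used by Bordemann \cite{Bor} for morphisms of star products. The local solutions form a gerbe, in the spirit of \cite{PS}, and this gerbe is constant along the source fibres. A monodromy principle, akin to Zhu's Lie II theorem \cite{Zhu}, then produces a global solution. The product is the unique solution of a transport equation, and uniqueness makes it associative.

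The stack cannot be replaced by the ordinary groupoid even when the latter exists. We show in the last section that the automorphisms of the unit, which the ordinary groupoid forgets, carry the Bohr--Sommerfeld rule. Our results are asymptotic: we do not construct a $C^*$-algebra at a fixed value of $\hbar$, which is the strongest form of the program.

\section{From quantized groupoids to star products}

The first two subsections collect the known results that we use.

\subsection{Background on stacky symplectic groupoids}

Let $M$ be a Poisson manifold of dimension $n$, and let $P$ be the Banach manifold of its cotangent paths of class $C^1$. The cotangent homotopy classes are the leaves of a foliation $\cF$ of $P$ of codimension $2n$ \cite{CaF,CrF}. Let $\Sigma$ be the \'etale stack presented by the \emph{monodromy} groupoid of $\cF$. A \emph{chart} of an \'etale stack is an \'etale map to it from a manifold. Sheaves and stacks on it are taken on the site of charts. The transversals to $\cF$ form an atlas of $\Sigma$. We need the following facts \cite{TZ1,TZ2}.

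\begin{itemize}
\item[(S1)] $\Sigma$ is a stacky Lie groupoid over $M$. Its source $s$ and target $t$ are the submersions given by the initial and the final point of a path, and its unit $\epsilon$ is given by the zero paths. The product $gh$ is defined when $s(g)=t(h)$. The associativity and unit laws hold up to coherent 2-isomorphisms, which we use without further mention.
\item[(S2)] $\Sigma$ has a multiplicative symplectic form $\omega$. We choose its sign so that $t$ is a Poisson map. The fibres of $s$ and $t$ are symplectically orthogonal. Thus the vector fields $X_f=\{t^*f,\cdot\}$ satisfy $[X_f,X_g]=X_{\{f,g\}}$, and $df\mapsto X_f$ identifies $t^*T^*M$ with $\ker ds$.
\item[(S3)] The unit extends to a symplectic chart $V\to\Sigma$, where $V$ is a neighbourhood of the zero section in $T^*M$. (Apply the Lagrangian neighbourhood theorem to the local groupoid of $\Sigma$.)
\end{itemize}

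Let $\Lambda_k$ be the stack of composable $k$-tuples, with $\Lambda_0=M$. By (S2) the map
\[
\Lambda_k\longrightarrow\Sigma\times\overline\Sigma{}^{\,k},\qquad (g_1,\dots,g_k)\longmapsto(g_1\cdots g_k;\,g_1,\dots,g_k)
\]
is a Lagrangian immersion. We call the first factor the \emph{output} and the others the \emph{inputs}.

For $k\geq1$, let $q\colon\Lambda_k\to\Lambda_{k-1}$ forget the first entry; for $k=1$ this means $q=s$. Inserting a unit gives a section of $q$, which we again denote by $\epsilon$. The fields $X_f$, acting on the first entry, span $\ker dq$. A \emph{box} is a chart $D\times Y$ of $\Lambda_k$, with $D$ and $Y$ open balls, on which $q$ is the projection to a chart $Y$ of $\Lambda_{k-1}$.

\subsection{Background on Fourier integral operators}

All operators are semiclassical, and all manifolds carry a fixed smooth density. A \emph{wave packet} on a manifold $N$ is a family $(u_\hbar)_{0<\hbar\le1}$ of smooth functions with a common compact support, of polynomial growth in $1/\hbar$, and microlocalized in a compact subset of $T^*N$. No regularity in $\hbar$ is required. We identify two wave packets if their difference is $O(\hbar^\infty)$ with all derivatives. For $U\subset T^*N$ open, $\cO(U)$ is the space of wave packets whose wave front set $\WF(u)$ lies in $U$. Pseudodifferential partitions of unity split a wave packet into finitely many with arbitrarily small wave front sets.

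Let $\Lambda\to T^*N'\times\overline{T^*N}$ be a Lagrangian immersion. A \emph{phase} is a local primitive $\psi$ on $\Lambda$ of $\xi'\,dx'-\xi\,dx$. A \emph{Fourier integral operator} with phase $\psi$ is given locally by a kernel
\[
(2\pi\hbar)^{-(d+\dim N)/2}\int_{\R^d}e^{i\phi(x',x,\theta)/\hbar}\,a(x',x,\theta;\hbar)\,d\theta,\qquad a\sim\sum_{j\ge0}\hbar^ja_j,
\]
where $\phi$ is a nondegenerate generating function for $\Lambda$ with critical value $\psi$. These operators, taken modulo microlocally $O(\hbar^\infty)$ ones and recorded together with their phases, form a sheaf $\cI(\Lambda)$ on $\Lambda$. When $N$ is a point we call them \emph{states}. We use the following standard calculus \cite{Dui,GS,Zwo}.

\begin{itemize}
\item[(F1)] The sections with a given phase form a sheaf of $\C[[\hbar]]$-modules which is locally isomorphic to $C^\infty_\Lambda[[\hbar]]$. Modulo $\hbar$ it is the sheaf of sections of a line bundle. The image $\sigma(F)$ of $F$ is its principal symbol, and $F$ is \emph{elliptic} if $\sigma(F)$ vanishes nowhere. The states along the zero section of $T^*N$ with phase zero are the elements of $C^\infty(N)[[\hbar]]$.
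\item[(F2)] Tensor products and transverse compositions of germs are defined, associative and $\C[[\hbar]]$-bilinear. Phases add and principal symbols multiply. In local trivializations these operations are series of bidifferential operators. An elliptic germ over a symplectomorphism is invertible.
\item[(F3)] The operators over the identity with phase zero form the sheaf $\Psi$ of pseudodifferential operators, in which $\sigma(\frac i\hbar[A,B])=\{\sigma(A),\sigma(B)\}$. Suppose that the symbols of $A'\in\Psi_{N'}$ and $A\in\Psi_N$ agree on $\Lambda$. Then $F\mapsto\frac i\hbar(A'F-FA)$ preserves $\cI(\Lambda)$. On principal symbols it acts as a first order operator, which differentiates along the pair of Hamiltonian vector fields of $\sigma(A')$ and $\sigma(A)$.
\item[(F4)] Let $\Lambda$ be the graph of a smooth map from a closed submanifold of $U$ to $U'$. Then a section of $\cI(\Lambda)$ defines a linear map $\cO(U)\to\cO(U')$. This map moves wave front sets by $\Lambda$, and it is compatible with restriction and composition.
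\item[(F5)] If $B\in\Psi$ has real principal symbol, then $e^{iB/\hbar}$ is an elliptic Fourier integral operator over the time one map of the corresponding Hamiltonian flow, wherever that map is defined.
\end{itemize}

\subsection{Quantizations}\label{ssec:quant}

\begin{defi}
A \emph{wave structure} on a symplectic \'etale stack $S$ consists of
\begin{itemize}
\item a symplectic atlas $U\to S$, where $U$ is a disjoint union of open subsets of cotangent bundles;
\item an elliptic section $\gamma\mapsto F_\gamma$ of $\cI(U\times_SU)$ such that $F_{\gamma\gamma'}=F_\gamma F_{\gamma'}$.
\end{itemize}
An isomorphism between two wave structures is an extension of both to the disjoint union of their atlases.
\end{defi}

Wave structures form a stack on $S$, and each open subset of a cotangent bundle has a standard one. Given a wave structure on $\Sigma$, the operators $F_\gamma$ glue the local sheaves $\Psi$ and $\cI$ into sheaves $\Psi$ on $\Sigma$ and $\cI(\Lambda_k)$ on $\Lambda_k$. We write $\cO(\Sigma)$ for the quotient of $\cO(U)$ by the relations $u=F_\gamma u$, where $\gamma$ ranges over the local bisections of $U\times_\Sigma U$ and $u$ has its wave front set in the domain of $\gamma$.

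Since $s$ and $t$ are submersions, substituting one of the relations $\Lambda_j$ into an input of $\Lambda_k$ is a transverse composition, with result $\Lambda_{j+k-1}$. So the following definition makes sense.

\begin{defi}\label{def:quant}
A \emph{quantization} of $\Sigma$ is a wave structure together with elliptic global sections $K$ of $\cI(\Lambda_2)$ and $\one$ of $\cI(\Lambda_0)$ such that
\[
K(K\otimes\id)=K(\id\otimes K),\qquad K(\one\otimes\id)=\id=K(\id\otimes\one).
\]
An isomorphism of quantizations is an isomorphism of wave structures which preserves $K$ and $\one$.
\end{defi}

For example, on $T^*G$ we may take the standard wave structure, convolution and the delta function, the last two rescaled by suitable powers of $\hbar$.

\begin{prop}\label{prop:algebra}
A quantization makes $\cO(\Sigma)$ into an associative algebra.
\end{prop}
\begin{proof}
Let $u,v\in\cO(U)$. Their wave front sets are compact. After splitting $u$ and $v$ into finite sums, we may therefore assume that these sets have neighbourhoods $W_1,W_2$ such that the multiplication $W_1\times_MW_2\to\Sigma$ lifts to $U$. As $W_1\times_MW_2$ is closed in $W_1\times W_2$, (F4) defines $K(u\otimes v)\in\cO(U)$.

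After a further splitting, any two lifts differ by a local bisection $\gamma$. Since $K$ is a section over the stack $\Lambda_2$, the two results then differ by $F_\gamma$. The same argument applies when $u$ or $v$ is changed by a relation. So the product is well defined on $\cO(\Sigma)$. For wave packets with sufficiently small wave front sets, associativity is the first equation of Definition \ref{def:quant}. The general case follows by linearity.
\end{proof}

\begin{lemma}\label{lem:normal}
Consider a wave structure on $\Sigma$ and an elliptic state $\one$ along $\Lambda_0$. After shrinking the chart $V$ of {\rm(S3)}, the induced wave structure on $V$ is isomorphic to the standard one in such a way that $\one$ corresponds to the constant function $1$.
\end{lemma}
\begin{proof}
Near each point of $M$ choose an isomorphism $F_j$ from the standard structure to the given one. Composing it with a constant $e^{ic/\hbar}$ and with multiplication by an invertible element of $C^\infty(M)[[\hbar]]$, we arrange that $F_j1=\one$. Then the phases of the $F_j$ agree near $M$, and their principal symbols agree along $M$. If $\chi_j$ is a subordinate partition of unity on $M$, the operator $F=\sum F_j\chi_j$ is defined and elliptic along $M$, hence on a neighbourhood of $M$. Now compose $F$ with multiplication by $F^{-1}\one$.
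\end{proof}

A \emph{star product} on $M$ is an associative $\C[[\hbar]]$-bilinear product
\[
f\star g=fg+\sum_{j\ge1}\hbar^jC_j(f,g)
\]
on $C^\infty(M)[[\hbar]]$, with bidifferential $C_j$, with unit $1$, and with $\frac i\hbar[f,g]=\{f,g\}+O(\hbar)$.

\begin{defi}
A \emph{deformation quantization} of $M$ is a $\C[[\hbar]]$-algebra $\cA$ with an identification $\cA/\hbar\cA=C^\infty(M)$, written $f\mapsto f_0$, which is isomorphic to the algebra of some star product. Isomorphisms are required to be the identity modulo $\hbar$.
\end{defi}

An isomorphism between two star products is automatically a series of differential operators. Indeed, by induction each of its coefficients has a bidifferential Hochschild coboundary, and so differs from a differential operator by a derivation. Thus isomorphism is the usual equivalence of star products.

For a quantization $Q$, let $\cA_Q$ be the module of states along $\Lambda_0$ which have the same phase as $\one$. Put $f\star g=K(f\otimes g)$ and $f_0=\sigma(f)/\sigma(\one)$.

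\begin{prop}\label{prop:restrict}
$\cA_Q$ is a deformation quantization of $M$. The formula $\tau_Q(f)=K(f\otimes\id)$ defines a unital homomorphism $\cA_Q\to\Psi(\Sigma)$ such that
\begin{equation}\label{eq:linear}
\sig(f):=\sigma(\tau_Q(f))=t^*f_0,\qquad \tau_Q(f)\one=f,\qquad \tau_Q(f)K=K(\tau_Q(f)\otimes\id).
\end{equation}
\end{prop}
\begin{proof}
By Lemma \ref{lem:normal} and (F1), $\cA_Q=C^\infty(M)[[\hbar]]$. By (F2), its product is a series of bidifferential operators with leading term $f_0g_0$. Comparison with $K(\one\otimes\id)=\id$ shows that $\tau_Q(f)$ has phase zero and principal symbol $t^*f_0$. The other identities follow from Definition \ref{def:quant}. Finally, (F3) and (S2) give $(\frac i\hbar[f,g])_0=\{f_0,g_0\}$.
\end{proof}

We call the functor $Q\mapsto\cA_Q$ \emph{restriction to the units}. The next two sections show that it is an equivalence.

\section{The quantum target map of a star product}

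We fix a deformation quantization $\cA$ of $M$. Everything in this section is local on $\Sigma$.

\begin{defi}
Let $U$ be a chart of $\Sigma$ with a wave structure. A \emph{quantum target map} on $U$ is a unital homomorphism of $\C[[\hbar]]$-algebras $\tau\colon\cA\to\Psi(U)$ such that $\sigma(\tau(f))=t^*f_0$.
\end{defi}

\begin{lemma}\label{lem:exist}
Each point of $\Sigma$ lies in a box which carries a wave structure and a quantum target map.
\end{lemma}
\begin{proof}
Take a box $B$ inside a Darboux chart, with $t(B)$ inside a coordinate chart of $M$. For the standard wave structure, $\Psi(B)$ is $C^\infty(B)[[\hbar]]$ with a bidifferential product. Identify $\cA$ with the algebra of a star product. We construct $\tau=t^*+\hbar\tau_1+\cdots$, where each $\tau_j$ is a differential operator along $t$, by successive corrections of $t^*$.

Suppose that, for some $j\geq1$,
\[
\tau(f)\tau(g)-\tau(f\star g)=\hbar^jc(f,g)+O(\hbar^{j+1}).
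\]
By associativity, $c$ is a bidifferential Hochschild cocycle of $C^\infty(M)$ with values in $C^\infty(B)$. In coordinates the Hochschild differential is linear over the coefficients, so the Hochschild--Kostant--Rosenberg theorem applies. It says that $c$ is the coboundary of a differential operator plus the antisymmetric part $\beta$ of $c$, and that $\beta$ is a biderivation. By (S2) we may regard $\beta$ as a 2-form along the fibres of $s$.

If $j=1$, then $\beta=0$ because $t$ is a Poisson map. Let $j\ge2$, and put
\[
R(f,g)=[\tau(f),\tau(g)]-\tau([f,g])=2\hbar^j\beta(f,g)+O(\hbar^{j+1}).
\]
The Jacobi identities of $\cA$ and $\Psi(B)$ give
\[
\sum_{\mathrm{cyclic}}\bigl([\tau(f),R(g,h)]+R(f,[g,h])\bigr)=0.
\]
The coefficient of $\hbar^{j+1}$ in this identity is
\[
\sum_{\mathrm{cyclic}}\bigl(X_f\beta(g,h)+\beta(f,\{g,h\})\bigr)=0,
\]
which says that $\beta$ is closed along the fibres. The Poincar\'e lemma with parameters gives $\beta=d\xi$ on $B$.

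Regard $\xi$ as the derivation $f\mapsto\xi(X_f)$, and replace $\tau$ by $\tau-2i\hbar^{j-1}\xi$. Since $\xi$ is a derivation and $2j-2\geq j$, the new map is still multiplicative modulo $\hbar^j$. The change in $R$ is $-2\hbar^jd\xi+O(\hbar^{j+1})$; the term quadratic in $\xi$ is a commutator, so it is $O(\hbar^{2j-1})$. Hence we may assume that $\beta=0$.

Now $c$ is a coboundary, and a change of $\tau_j$ makes $\tau$ multiplicative modulo $\hbar^{j+1}$. Each coefficient is changed at most twice, so the process converges on the fixed box $B$. The limit is unital, because $\tau(1)$ is an idempotent with symbol $1$.
\end{proof}

Let $k\ge1$. Suppose that near a point of $\Lambda_k$ we are given wave structures on the output and on the inputs, together with quantum target maps $\tau'$ on the output and $\tau$ on the first input. A section $F$ of $\cI(\Lambda_k)$ is \emph{$\cA$-linear} if
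\[
\tau'(f)\,F=F\,(\tau(f)\otimes\id)\qquad\text{for all }f\in\cA.
\]
We write $\cL_k$ for the sheaf of elliptic $\cA$-linear sections.

\begin{lemma}\label{lem:transport}
On every sufficiently small box $D\times Y$, the sheaf $\cL_k$ has a section, and it is the pullback along $q$ of a sheaf on $Y$.
\end{lemma}
\begin{proof}
Fix a phase on the box. We abbreviate $\tau(f)\otimes\id$ to $\tau(f)$. Since $t(g_1\cdots g_k)=t(g_1)$, (F3) applies to the operators
\[
\nabla_fF=\tfrac i\hbar\bigl(\tau'(f)F-F\tau(f)\bigr).
\]
Because $\tau$ and $\tau'$ are homomorphisms,
\begin{align}
\nabla_{f\star g}F&=\tau'(f)\,\nabla_gF+(\nabla_fF)\,\tau(g),\label{eq:leibniz}\\
\nabla_f\nabla_gF-\nabla_g\nabla_fF&=\nabla_{\frac i\hbar[f,g]}F.\label{eq:flat}
\end{align}

Let $\nabla^0_f$ be the operator induced by $\nabla_f$ on principal symbols. It depends only on $f_0$, and it differentiates along $X_{f_0}$. By \eqref{eq:leibniz} it is a derivation in $f_0$, so it depends linearly on $df_0$. Thus $\nabla^0$ is a connection along the fibres of $q$ on the line bundle of symbols. It is flat by \eqref{eq:flat}. The symbol of an $\cA$-linear section is parallel.

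Conversely, let $F$ have a parallel symbol. Suppose that $\nabla_fF$ is divisible by $\hbar^j$ for all $f$, where $j\geq1$, and let $c_f$ be the symbol of $\hbar^{-j}\nabla_fF$. By \eqref{eq:leibniz}, $c$ is a 1-form along the fibres with values in the line bundle. By \eqref{eq:flat} it is closed. Hence $c=\nabla^0b$ on the box. Subtract from $F$ the product of $\hbar^j$ and an operator with symbol $b$. Then $\nabla_fF$ becomes divisible by $\hbar^{j+1}$. In the limit we obtain an $\cA$-linear section with the given symbol.

Let $N(D\times Y)$ be the module of $\cA$-linear sections with the chosen phase. It is $\hbar$-adically complete and torsion free, and an element with zero symbol is $\hbar$ times an element. We have therefore shown that
\begin{equation}\label{eq:graded}
N(D\times Y)/\hbar N(D\times Y)=\{\text{parallel symbols on }D\times Y\}.
\end{equation}
The same holds on every smaller box. A nowhere vanishing parallel symbol exists, which gives a section of $\cL_k$.

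For balls $D'\subset D$ and $Y'\subset Y$, the restriction map $N(D\times Y')\to N(D'\times Y')$ is bijective modulo $\hbar$ by \eqref{eq:graded}. Hence it is bijective. Restriction is also bijective on phases, and it preserves and reflects ellipticity. So $\cL_k$ is the pullback of the sheaf $Y'\mapsto\cL_k(D\times Y')$.
\end{proof}

\begin{lemma}\label{lem:evaluate}
Suppose that the given point is in the image of $\epsilon\colon\Lambda_{k-1}\to\Lambda_k$. Let $\one$ be an elliptic state along $\Lambda_0$ for the wave structure on the first input. Then $F\mapsto F(\one\otimes\id)$ is an isomorphism from $\epsilon^{-1}\cL_k$ onto the sheaf of elliptic sections of $\cI(\Lambda_{k-1})$.
\end{lemma}
\begin{proof}
Choose a box in which $\epsilon$ is the inclusion of $\{0\}\times Y$. The map is bijective on phases, and it is $\C[[\hbar]]$-linear for a fixed phase. Modulo $\hbar$, it restricts a parallel symbol to $\{0\}\times Y$ and multiplies it by $\sigma(\one)$. By \eqref{eq:graded} this is a bijection onto the symbols on $Y$, and it preserves and reflects ellipticity. Completeness gives the claim on the box, and likewise on all smaller ones.
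\end{proof}

\section{From star products to quantized groupoids}

We now pass from local to global statements. The next lemma is the reason for using the monodromy groupoid of $\cF$ instead of its leaf space.

Call a stack of groupoids on $\Lambda_k$ \emph{constant along the fibres} if, on the boxes $D\times Y$ of some atlas, it is equivalent to the pullback of a stack on $Y$. This includes the case of sheaves of sets.

\begin{lemma}\label{lem:monodromy}
Let $k\geq1$, and let $\cC$ be a stack on $\Lambda_k$ which is constant along the fibres. Then the restriction functor
\[
\epsilon^*\colon\cC(\Lambda_k)\longrightarrow(\epsilon^{-1}\cC)(\Lambda_{k-1})
\]
is an equivalence.
\end{lemma}
\begin{proof}
We have $\Lambda_k=\Sigma\times_M\Lambda_{k-1}$, and both sides satisfy descent on $\Lambda_{k-1}$. So we may replace $\Lambda_{k-1}$ by a chart $Y$, and $\Lambda_k$ by $\Sigma_Y=\Sigma\times_MY$. Put $P_Y=P\times_MY$. The endpoints of a path are constant on the leaves of $\cF$. Hence $\cF$ induces a foliation of $P_Y$, whose monodromy groupoid presents $\Sigma_Y$. Let $\varpi\colon P_Y\to\Sigma_Y$ be the quotient map, and put $\cC'=\varpi^{-1}\cC$.

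(Part I. Descent from the path space.) We claim that $\varpi^*\colon\cC(\Sigma_Y)\to\cC'(P_Y)$ is an equivalence. On a foliation chart, $\varpi$ is the projection to a transversal. For a sufficiently fine cover by foliation charts, an object of $\cC'(P_Y)$ is therefore given by objects of $\cC$ on the transversals and by gluing isomorphisms on the overlaps. These isomorphisms are locally pulled back from the transversals, so they are locally constant along the leaves.

Cover a leafwise path by a chain of such charts, and compose the gluing isomorphisms. This gives an isomorphism between the germs of objects at its two ends. As in the construction of holonomy, the cocycle condition shows that the result is independent of the chain and invariant under leafwise homotopy. One chain serves all nearby paths, so the result depends continuously on the path. We have obtained a descent datum for the monodromy groupoid restricted to the transversals, that is, an object of $\cC(\Sigma_Y)$. The same construction applies to morphisms, and it is quasi-inverse to $\varpi^*$.

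(Part II. Contraction of the path space.) Let $Z$ be a topological space, and let $\cD$ be a stack on $Z\times[0,1]$ which is locally pulled back from $Z$. Then restriction to any $Z\times\{\lambda\}$ is an equivalence on global sections. Indeed, since the interval is compact, the stalk at $z$ of the direct image of $\cD$ on $Z$ is the groupoid of sections over $\{z\}\times[0,1]$ (proper base change; see \cite[Section 7.3]{Lur}). On this interval $\cD$ is locally constant, so its sections are equivalent to any of its stalks.

Define $r\colon P_Y\times[0,1]\to P_Y$ by $r_\lambda(a,y)=(a_\lambda,y)$, where $a_\lambda(u)=\lambda a(\lambda u)$. The map $r$ is continuous and commutes with the projection $p\colon P_Y\to Y$. Moreover $r_1=\id$ and $r_0=ep$, where $e$ is the inclusion of the zero paths. Since $\cC$ is constant along the fibres, the preceding paragraph applies to $\cD=r^{-1}\cC'$. Comparing the restrictions to $\lambda=1$ and $\lambda=0$, we find that
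\[
p^*e^*\colon\cC'(P_Y)\longrightarrow(p^{-1}e^{-1}\cC')(P_Y)
\]
is an equivalence.

The same argument applies with $p^{-1}e^{-1}\cC'$ in place of $\cC'$. Since $pe=\id$, it shows that $p^*$ is an equivalence on the global sections of $e^{-1}\cC'$. Hence $e^*$ is an equivalence on $\cC'(P_Y)$. As $\epsilon=\varpi e$, the lemma follows from Part I.
\end{proof}

\begin{prop}\label{prop:pointed}
There exist a wave structure on $\Sigma$, a quantum target map $\tau\colon\cA\to\Psi(\Sigma)$, and an elliptic state $\one$ along $\Lambda_0$. Between any two such triples there is exactly one isomorphism.
\end{prop}
\begin{proof}
Let $\cC$ be the stack on $\Sigma$ whose objects are the wave structures equipped with a quantum target map. Its sheaves of isomorphisms are the sheaves $\cL_1$. By Lemma \ref{lem:exist}, $\cC$ has objects locally. By Lemma \ref{lem:transport}, any two objects are locally isomorphic.

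On a small box, $\cC$ is therefore the stack of torsors under the automorphism sheaf of one object. By Lemma \ref{lem:transport} again, that sheaf is pulled back along $s$. So $\cC$ is constant along the fibres, and Lemma \ref{lem:monodromy} identifies $\cC(\Sigma)$ with $(\epsilon^{-1}\cC)(M)$.

Consider the pairs consisting of an object of $\epsilon^{-1}\cC$ and an elliptic state along $\Lambda_0$. They form a stack on $M$ which has objects locally. By Lemma \ref{lem:evaluate} with $k=1$, there is exactly one isomorphism between any two of its objects over the same open set. The local objects therefore glue to a global one, which is unique up to a unique isomorphism.
\end{proof}

Fix such a triple, and use it for the output and for all the inputs. The sheaves $\cL_k$ are then defined on the whole of $\Lambda_k$. Lemmas \ref{lem:transport}, \ref{lem:evaluate} and \ref{lem:monodromy} give the following statement.

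\begin{lemma}\label{lem:free}
For each $k\geq1$, the map $F\mapsto F(\one\otimes\id)$ is a bijection from $\cL_k(\Lambda_k)$ onto the set of elliptic global sections of $\cI(\Lambda_{k-1})$. \qed
\end{lemma}

In particular, there is a unique $K\in\cL_2(\Lambda_2)$ with $K(\one\otimes\id)=\id$. It is a quantization. Indeed, $K(\id\otimes\one)$ and $\id$ both belong to $\cL_1(\Lambda_1)$ and both send $\one$ to $\one$, so they are equal. Likewise, $K(K\otimes\id)$ and $K(\id\otimes K)$ are elliptic and $\cA$-linear, and
\[
K\bigl(K(\one\otimes\id)\otimes\id\bigr)=K=K(\one\otimes K).
\]
By Lemma \ref{lem:free} with $k=3$, they are equal. We arrive at our main result.

\begin{thm}\label{thm:main}
Let $\Sigma\rra M$ be the stacky symplectic groupoid of an arbitrary Poisson manifold. Restriction to the units is an equivalence from the groupoid of quantizations of $\Sigma$ to the groupoid of deformation quantizations of $M$. In particular, $\Sigma$ always has a quantization.
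\end{thm}
\begin{proof}
Given $\cA$, let $Q$ be the quantization just constructed. The map $\cA\to\cA_Q$, $f\mapsto\tau(f)\one$, is the identity modulo $\hbar$, so it is bijective. It is multiplicative because
\[
K\bigl(\tau(f)\one\otimes\tau(g)\one\bigr)=\tau(f)K\bigl(\one\otimes\tau(g)\one\bigr)=\tau(f\star g)\one.
\]
Thus the functor is essentially surjective.

Let $Q$ and $Q'$ be quantizations, and let $\theta\colon\cA_Q\to\cA_{Q'}$ be an isomorphism. By Proposition \ref{prop:restrict}, $\tau_Q$ and $\tau_{Q'}\theta$ are quantum target maps for $\cA_Q$. By Proposition \ref{prop:pointed}, there is exactly one isomorphism $F$ of wave structures which intertwines them and sends $\one$ to $\one'$. By \eqref{eq:linear}, $F$ induces $\theta$, and both $K$ and $K'$ are $\cA_Q$-linear. Lemma \ref{lem:free} then shows that $F$ carries $K$ to $K'$.

Conversely, an isomorphism of quantizations which induces $\theta$ intertwines $\tau_Q$ with $\tau_{Q'}\theta$, so it equals $F$. Hence the functor is fully faithful. The last assertion follows from the existence of star products \cite{Kon}.
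\end{proof}

By Kontsevich's classification, the isomorphism classes of quantizations of $\Sigma$ correspond to the complex formal Poisson structures deforming the given one, modulo formal diffeomorphisms.

\section{Relation to Kontsevich's formula}

We now read Theorem \ref{thm:main} in the chart $V\subset T^*M$, where wave packets are functions on $M$.

A series $\sum\hbar^jD_j$ of differential operators on $M$ is \emph{natural} if $D_j$ has order at most $j$. Its \emph{symbol} is the formal series $\sum\sigma_j(D_j)$ in the fibre coordinates of $T^*M$, where $\sigma_j$ denotes the symbol of order $j$. By Borel's lemma, the natural series are exactly the operators induced on $C^\infty(M)[[\hbar]]$ by the sections of $\Psi$ near the zero section. The symbol is then the Taylor series of the principal symbol.

\begin{defi}
A star product is \emph{natural} if, for every real function $f$, the operator $g\mapsto f\star g$ is natural and has a real symbol.
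\end{defi}

Apart from the reality condition, this is a one-sided form of the definition of Gutt and Rawnsley \cite{GR}. Kontsevich's star product on $\R^n$ is natural, since its coefficient $C_j$ is $i^{-j}$ times a real operator of order at most $j$ in each argument. By \eqref{eq:linear}, the star product obtained from a quantization and Lemma \ref{lem:normal} is natural too. So every star product is equivalent to a natural one.

Let $\mathfrak n$ be the real Lie algebra of the series $\frac i\hbar B$, where $B$ is natural, is divisible by $\hbar^2$, and has a real symbol. The next lemma is a variant of a result in \cite{GR}.

\begin{lemma}\label{lem:natural}
Every isomorphism between two natural star products lies in $\exp\mathfrak n$.
\end{lemma}
\begin{proof}
Conjugation by $\exp\mathfrak n$ preserves the natural series with real symbol. Hence $\exp\mathfrak n$ carries natural star products to natural star products.

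Let $T=\id+\hbar^rT_r+\cdots$, with $r\geq1$, be an isomorphism from $\star$ to $\star'$. The coefficient of $\hbar^r$ in $T(f\star g)=Tf\star'Tg$ gives
\[
[T_r,f]=T_r(f)+C'_r(f,\cdot)-C_r(f,\cdot).
\]
For real $f$, the right hand side has order at most $r$, and its symbol of order $r$ is real. So $T_r$ has order at most $r+1$. Since
\[
\sigma_r([T_r,f])=-i\langle\partial_\xi\sigma_{r+1}(T_r),df\rangle,
\]
the symbol $\sigma_{r+1}(T_r)$ is purely imaginary. Thus $\hbar^rT_r\in\mathfrak n$. Replace $T$ by $\exp(-\hbar^rT_r)\,T$, and repeat. The Campbell--Hausdorff formula, which converges $\hbar$-adically, combines the resulting factors into one exponential.
\end{proof}

\begin{thm}\label{thm:local}
Let $\star$ be a natural star product on $M$. There are a chart $V\to\Sigma$ as in {\rm(S3)}, a neighbourhood $V_0\subset V$ of the zero section, and a family $\star_\hbar$ of bilinear operators on $C^\infty_c(M)$ with the following properties.
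\begin{enumerate}
\item $\star_\hbar$ is a Fourier integral operator associated with the graph of the multiplication, and it is elliptic near the units.
\item $(u\star_\hbar v)\star_\hbar w=u\star_\hbar(v\star_\hbar w)+O(\hbar^\infty)$ for all $u,v,w\in\cO(V_0)$.
\item For $f$ and $g$ independent of $\hbar$, the asymptotic expansion of $f\star_\hbar g$ is $f\star g$.
\end{enumerate}
If $M$ is compact, the uniform estimate \eqref{eq:uniform} holds.
\end{thm}
\begin{proof}
Take the quantization corresponding to $\star$, and put it in the form of Lemma \ref{lem:normal}. It induces a natural star product $\star'$ on $C^\infty(M)[[\hbar]]$ which is isomorphic to $\star$. By Lemma \ref{lem:natural}, the isomorphism is $\exp(\frac i\hbar B)$ with $\frac i\hbar B\in\mathfrak n$.

Choose a pseudodifferential operator $\widetilde B$ with real principal symbol which induces $B$. Its principal symbol vanishes to second order along the zero section. So its Hamiltonian flow fixes the zero section, and is defined near it up to time one. By (F5), $e^{i\widetilde B/\hbar}$ is an elliptic Fourier integral operator. It acts on $C^\infty(M)[[\hbar]]$ as $\exp(\frac i\hbar B)$, because both operators solve the same evolution equation. Changing the chart by this operator, we may assume that $\star'=\star$.

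The unit constraint lifts the multiplication to $V$ along $M\subset V\times_MV$. Since $V\to\Sigma$ is \'etale, the lift extends to a neighbourhood of $M$. For these lifts the associator is the identity along $M$, by coherence. As the groupoid $V\times_\Sigma V$ is \'etale, the associator is the identity near $M$. So near the units $K$ is an operator from $M\times M$ to $M$, and it satisfies the associativity equation for the standard wave structure.

Let $\star_\hbar$ be a properly supported Borel sum of $K$, cut off away from the units. Choose $V_0$ so small that the pairs and triples of composable elements of $V_0$, and their partial products, lie in the region where the cutoff is one and the equation holds. Then (1) and (3) hold by construction, and (2) follows from (F4).

Let $M$ be compact, and choose $\delta$ with $\{|\xi|^2\le\delta\}\subset V_0$. For each $\hbar$, choose unit vectors $u_\hbar,v_\hbar,w_\hbar$ in the given finite-dimensional spectral subspace which maximize the left hand side of \eqref{eq:uniform}. These families belong to $\cO(V_0)$, so (2) gives the estimate.
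\end{proof}

\begin{remark}
On $M=\R^n$, the output point $x$ and the input covectors $p_1,p_2$ are coordinates on $\Lambda_2$ near the units. In terms of the semiclassical Fourier transform, the product therefore reads
\[
(u\star_\hbar v)(x)=(2\pi\hbar)^{-2n}\int e^{iS(p_1,p_2,x)/\hbar}\,a(p_1,p_2,x;\hbar)\,\hat u(p_1)\hat v(p_2)\,dp_1dp_2,
\]
with $a\sim\sum\hbar^ja_j$. By (3), the Taylor series of $S$ and of the $a_j$ at $p_1=p_2=0$ are obtained by applying $\star$ to two plane waves. For Kontsevich's formula, this is the expansion by number of loops. Thus all its loop orders are Taylor series of smooth functions which solve the associativity equations on one common neighbourhood. For the tree part, this is the result of \cite{Cab}.
\end{remark}

\section{Relation to the isotropy groups}

The isotropy group of $\Sigma$ at $x\in M$ is an \'etale stacky Lie group. By \cite{TrZ}, its identity component is a crossed module $\partial\colon\Gamma_x\to G_x$, where $\Gamma_x$ is its fundamental group and $G_x$ is a simply connected Lie group. The kernel $\Pi_x$ of $\partial$ is the automorphism group of the unit $\epsilon(x)$. We determine how it acts on wave packets.

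Assume that $M$ is integrable. Then the leaf space $\Sigma_0=P/\cF$ is the symplectic groupoid of $M$ with simply connected source fibres. The map $\Sigma\to\Sigma_0$ is an \'etale gerbe, and the automorphisms of points of $\Sigma$ act trivially on the germs of charts. The leaf of the zero path at $x$ is the loop space of the source fibre of $\Sigma_0$ over $x$. So $\Pi_x$ is the second homotopy group of that fibre.

Let $Q$ be a quantization of $\Sigma$. For $\gamma\in\Pi_x$, the operator $F_\gamma$ is elliptic and lies over the identity. Hence
\[
F_\gamma\one=e^{ia(\gamma)/\hbar}z_\gamma,
\]
where $a(\gamma)\in\R$, and $z_\gamma$ is the germ at $x$ of an invertible element of $\cA_Q$.

\begin{lemma}\label{lem:central}
The germ $z_\gamma$ is central. Every automorphism of a point $g\in\Sigma$ with $t(g)=x$ acts as $e^{ia(\gamma)/\hbar}\tau_Q(z_\gamma)$ for some $\gamma\in\Pi_x$, and every $\gamma$ occurs.
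\end{lemma}
\begin{proof}
Right translation by $g$ is an equivalence, so the automorphisms of $g$ are exactly the products $\gamma\cdot\id_g$. Since $K$ is a section over the stack $\Lambda_2$, it is invariant under the automorphism $(\gamma,\id_g)$. That is,
\[
F_{\gamma\cdot\id_g}K=K(F_\gamma\otimes\id).
\]
Inserting $\one$ in the first input gives $F_{\gamma\cdot\id_g}=e^{ia(\gamma)/\hbar}K(z_\gamma\otimes\id)$, as claimed.

In the same way, $F_{\id_g\cdot\gamma}=e^{ia(\gamma)/\hbar}K(\id\otimes z_\gamma)$ when $s(g)=x$. For $g=\epsilon(x)$, both $\gamma\cdot\id_g$ and $\id_g\cdot\gamma$ equal $\gamma$, by the naturality of the unit constraints. So left and right multiplication by $z_\gamma$ agree.
\end{proof}

\begin{lemma}\label{lem:area}
Up to a sign fixed by the orientation conventions, $a(\gamma)$ is the integral of $\omega$ over the sphere $\gamma$.
\end{lemma}
\begin{proof}
The phases of the gluing operators form a cocycle. They define a principal $\R$-bundle on $\Sigma$, on which the Liouville forms of the charts define a connection with curvature $\pm\omega$. The automorphism $\gamma$ acts on the fibre over $\epsilon(x)$ as translation by $\pm a(\gamma)$.

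Represent $\gamma$ by a leafwise loop $c$ in $P$. In the notation of Lemma \ref{lem:monodromy}, the map $(u,\lambda)\mapsto\varpi(c(u)_\lambda)$ is a disc in $\Sigma$ which lifts the sphere $\gamma$ in $\Sigma_0$. Its boundary is the constant path at $\epsilon(x)$, closed up by the automorphism $\gamma$. The claim follows from Stokes' theorem.
\end{proof}

A wave structure on $\Sigma$ descends along the gerbe $\Sigma\to\Sigma_0$ exactly when all the automorphisms act trivially, and then $K$ and $\one$ descend with it. The same holds for the spaces of wave packets when $\hbar$ is restricted to a subset of $(0,1]$. The two lemmas therefore give the following quantization rule, which is an all-orders form of the rule of Karasev and Maslov \cite{KM}.

\begin{thm}\label{thm:BS}
Let $M$ be integrable, and let $Q$ be a quantization of $\Sigma$.
\begin{enumerate}
\item $Q$ comes from a quantization of $\Sigma_0$ if and only if $\int_\gamma\omega=0$ and $z_\gamma=1$ for all $x\in M$ and $\gamma\in\Pi_x$.
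\item Let $\hbar$ be restricted to a set $E\subset(0,1]$ which accumulates at zero. Then the wave packets and their product descend to $\Sigma_0$ if and only if each $z_\gamma$ is a constant series and
\[
e^{ia(\gamma)/\hbar}z_\gamma=1+O(\hbar^\infty)\qquad\text{for }\hbar\in E.
\]
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{lem:central}, the stated conditions make all the automorphisms act trivially. Conversely, if they act trivially, apply $F_\gamma$ to a cutoff of $\one$. This gives $e^{ia(\gamma)/\hbar}z_\gamma=1+O(\hbar^\infty)$ near $x$, for $\hbar$ in the given range. Comparing the values at two points shows that $z_\gamma$ is constant. When the range is all of $(0,1]$, the equation forces $a(\gamma)=0$ and $z_\gamma=1$. Lemma \ref{lem:area} identifies $a(\gamma)$.
\end{proof}

Thus a symplectic groupoid with 2-connected source fibres is quantized by every star product on its base. On the other hand, for $M=S^2$ the ordinary groupoid $S^2\times\overline{S^2}$ has no quantization in the sense of Definition \ref{def:quant}, while the stacky one does. In the algebra $\cO(\Sigma)$ of Proposition \ref{prop:algebra}, the relations $u=F_\gamma u$ impose the Bohr--Sommerfeld rule. This algebra can therefore be much smaller than its local pieces, and the full information is carried by the quantization itself.

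\end{document}
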